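# A quasi-polynomial Burnside–Schur theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a finite set of invertible $d\times d$ matrices over a field generates an infinite group, then some word of length at most $\exp((\log d)^{3+o(1)})$ has infinite order. The bound does not depend on the field or on the number of generators. We also show that Breuillard's height gap is at least $\exp(-O(\sqrt{d\log d}))$. The gap is at least inverse quasi-polynomial for groups of diagonalizable matrices, and at least inverse polynomial for neat groups.

## 1. Introduction

Throughout, $S$ is a finite set of invertible matrices with $1\in S=S^{-1}$, so that $S^k$ is the set of words of length at most $k$. Let $N(d)$ be the least integer with the following property: whenever $S\subset \mathrm{GL}_d$, over any field, generates an infinite group, $S^{N(d)}$ contains an element of infinite order.

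### Previous results

The Burnside–Schur theorem says that a finitely generated torsion linear group is finite. Whang [W] proved a quantitative version over $\mathbb C$, with a nonconstructive length bound depending on $d$ and on the number $r$ of generators. He obtained the bound $3r$ for $d=2$, and raised the problem of constructing explicit finite test sets ("Burnside sets") in every dimension.

Earlier, Breuillard [B1] had proved that $N(d)<\infty$, answering a question of Bartholdi and Cornulier. He deduced this from his height gap theorem: if $S\subset\mathrm{GL}_d(\overline{\mathbb Q})$ generates a group that is not virtually solvable, then its normalized height satisfies $\hat h(S)\ge\varepsilon_d>0$. His constants are effective in principle but are not estimated.

Chen, Hurtado and Lee [CHL] gave a second proof of the gap. Their constant depends on the length of an almost law for $U(d)$, for which they quote a bound of order $10^{10^d}$. They note that $\varepsilon_d=O(1/d)$ and record Breuillard's question whether $\varepsilon_d\ge d^{-O(1)}$. To my knowledge, nothing better than a doubly exponential bound was known for either $N(d)$ or $1/\varepsilon_d$.

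### New results

For $d\ge2$ put
$$L(d)=(\log d)^3\log\log 3d .$$

**Theorem 1.** There is an absolute constant $C$ such that, for all $d\ge 2$,
$$d\le N(d)\le \exp(C\,L(d)).$$

Thus a $d$-dimensional representation of a finitely generated group has finite image if and only if every word of length at most $\exp(CL(d))$ has image of finite order. This solves Whang's problem in all dimensions, with a length bound that is quasi-polynomial in the optimal one.

Recall that a linear group is *neat* if the eigenvalues of each element generate a torsion-free group.

**Theorem 2.** Let $S\subset\mathrm{GL}_d(\overline{\mathbb Q})$ generate a group $\Gamma$ that is not virtually solvable. With an absolute constant $C$:

1. $\hat h(S)\ge\exp(-C\sqrt{d\log d})$.
2. If every element of $\Gamma$ is diagonalizable, then $\hat h(S)\ge\exp(-CL(d))$.
3. If $\Gamma$ is neat, then $\hat h(S)\ge d^{-C}$.

Polynomial bounds for $N(d)$, and for $1/\varepsilon_d$ in general, are not proved here. The classification of finite simple groups is used only in Lemma 8.1, which serves only the virtually unipotent case of Theorem 1.

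### Outline

In the main case, $\Gamma$ is Zariski dense in a simple algebraic group. A large torsion ball makes the generators almost isometric at all places of a number field. We work with all almost isometric elements of $\Gamma$, which include arbitrarily high powers of short torsion words (§4). The central step shows that a nontrivial almost isometric element differs from the identity by a matrix of rank proportional to the dimension (§5).

It follows that the order of a short word has only $O(\log d)$ prime factors. Short words therefore satisfy a Galois-twisted trace identity of polylogarithmic degree. Linear algebra extends this identity from a ball of quasi-polynomial radius to all of $\Gamma$, where it is false (§6).

All implied constants are absolute.

## 2. Preliminaries

We use Schreier's lemma: a subgroup of index $j$ in $\langle S\rangle$ is generated by its elements in $S^{2j}$.

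**Lemma 2.1 (escape).** A matrix coefficient $g\mapsto\xi(\pi(g)x)$ of an $N$-dimensional representation that vanishes on $S^N$ vanishes on $\langle S\rangle$.

*Proof.* The spans of $\pi(S^k)x$ increase strictly until they stabilize. ∎

Sums and products of matrix coefficients are coefficients of direct sums and tensor products.

### Places and heights

Algebraic data are defined over a number field $K$, which we enlarge when needed. We index archimedean places by embeddings $K\to\mathbb C$, each of weight $1/[K:\mathbb Q]$. A finite place $v\mid p$ has weight $[K_v:\mathbb Q_p]/[K:\mathbb Q]$, and $|p|_v=1/p$.

Write $\int$, $\int_\infty$ and $\int_{\rm fin}$ for weighted sums over all, archimedean and finite places. Then $\int_\infty1=1$, the product formula reads $\int\log|x|=0$, and the Weil height is $h(x)=\int\log^+|x|$.

Let $\rho_v(S)=\lim_k\max_{g\in S^k}\|g\|_v^{1/k}$ be the joint spectral radius. The normalized height of [B1] is
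$$\hat h(S)=\int\log\rho_v(S).$$
Let $\operatorname{spr}$ denote the largest absolute value of an eigenvalue of a matrix or set of matrices. We use the following facts about $n\times n$ matrices, all of which are in [B2].

* **(J1)** $\rho(S)=\sup_k\operatorname{spr}(S^k)^{1/k}$. Over $\mathbb C$ this is the Berger–Wang theorem.
* **(J2)** Over $\mathbb C$, we have $\rho(S)\le 2^8n^5\max_{k\le 2n^3}\operatorname{spr}(S^k)^{1/k}$ and $\inf_x\max_{s\in S}\|xsx^{-1}\|\le n\rho(S)$.
* **(J3)** Over a complete algebraically closed non-archimedean field, $\rho(S)=\max_{k\le n^2}\operatorname{spr}(S^k)^{1/k}=\inf_x\max_{s\in S}\|xsx^{-1}\|$.

### Displacement

An *adelic norm* on $K^n$ consists of a Hermitian norm at each archimedean place and a norm $y\mapsto\max_i|(x_vy)_i|_v$ at each finite place. Here $x_v\in\mathrm{GL}_n(K_v)$, and $x_v=1$ for almost all $v$. Such a norm extends to larger fields, duals and exterior powers.

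We write $\|\cdot\|$ for operator norms and $\|\cdot\|_2$ for Hilbert–Schmidt norms. Put
$$\ell_v(g)=\log\max(\|g\|_v,\|g^{-1}\|_v),\qquad D(g)=\int\ell_v(g).$$
The *displacement* $D$ is nonnegative, subadditive and invariant under inversion.

The next lemma follows the displacement estimates of [B1] and [BF].

**Lemma 2.2.** If $S\subset\mathrm{GL}_n(\overline{\mathbb Q})$ and $\hat h(S)\le\varepsilon$ with $0<\varepsilon\le1$, then some adelic norm has $D(s)=O(n\sqrt\varepsilon)$ for all $s\in S$.

*Proof.* At the finitely many finite places where $S$ is not integral, apply (J3) with algebraic $x$ and enlarge $K$. The finite places then contribute at most $2\varepsilon$.

Fix an archimedean place and let $M=\lceil1/\varepsilon\rceil$. The Hermitian norms form a CAT(0) space. The distance from $o$ to $go$ lies between $\ell(g)$ and $\sqrt n\,\ell(g)$, where $\ell$ is computed in the norm $o$.

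Let $c_k$ and $r_k$ be the circumcentre and circumradius of $S^ko$. By (J2) applied to $S^M$, we can choose $o$ so that
$$r_M\le\sqrt n\,(\log 2n+M\log\rho_v(S)).$$
Some $k<M$ has $r_{k+1}^2-r_k^2\le r_M^2/M$. Since $sS^ko\subset S^{k+1}o$, strong convexity of squared distance gives $\operatorname{dist}(sc_k,c_{k+1})^2\le r_{k+1}^2-r_k^2$ for every $s\in S$, including $s=1$. Hence $\ell_v(s)\le2r_M/\sqrt M$ in the norm $c_k$. Now integrate. ∎

### Standing assumptions for §§3–6

Let $V=\overline{\mathbb Q}^{\,n}$ with $n\ge2$. Let $G\subset\mathrm{SL}(V)$ be a connected almost simple algebraic group acting irreducibly, and let $\Gamma=\langle S\rangle$ be Zariski dense in $G$. The conjugates of a non-scalar element of $G$ generate $G$, so no non-scalar matrix commutes with all of them.

We fix an adelic norm and a number $\delta>0$ with
$$D(s)\le\delta\qquad(s\in S).$$
We always assume $\delta\le n^{-A_0}$ for a sufficiently large absolute constant $A_0$. Within this range we are free to increase $\delta$.

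A quantity is *small* if its size is at most $n^{O(1)}\delta^{\Omega(1)}$. A statement holds *at most places* if it holds at all archimedean places outside a set of small weight. By Markov's inequality, a nonnegative function with small integral is small at most places. The converse holds for functions bounded by $n^{O(1)}$.

At an archimedean place, let $u_g$ be the unitary factor in the polar decomposition of $g$. Then $\|g-u_g\|\le e^{\ell(g)}-1$. So if $D(g),D(g')\le\delta$, both $g-u_g$ and $u_{gg'}-u_gu_{g'}$ are small at most places.

## 3. Two consequences of irreducibility

Put $\psi(j)=j(n-j)$. Then $0\le \psi\le n^2/4$ on $[0,n]$, and
$$\psi(j-i)+\psi(j+i)=2\psi(j)-2i^2.$$

Without the bound on word length, the next inequality appears in [JS] and [VZ]. Our iteration is modelled on that of Lovász and Simonovits [LS].

**Lemma 3.1.** For subspaces $U,F\subset V$ there is $w\in S^{n^5}$ with $\dim(U\cap wF)\le\dim U\dim F/n$. The same holds in $V^*$.

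*Proof.* Choose $S_0\subset S$ of size at most $n^2$ with the same linear span as $S$. Every proper nonzero subspace is moved by some element of $S_0$.

Let $w_k$ be a product of $k$ independent factors, each equal to $1$ with probability $1/2$ and otherwise uniform in $S_0$. Put $\varphi_k(U)=\mathbb E\dim(U\cap w_kF)$. This function is supermodular, so
$$\varphi_{k+1}(U)=\tfrac12\mathbb E_{s\in S_0}\big[\varphi_k(U)+\varphi_k(s^{-1}U)\big]\le\tfrac12\mathbb E_{s\in S_0}\big[\varphi_k(U\cap s^{-1}U)+\varphi_k(U+s^{-1}U)\big].$$
Let $j=\dim U$. The last two spaces have dimensions $j-i_s$ and $j+i_s$, and $\mathbb E\,i_s^2\ge n^{-2}$ when $0<j<n$. By induction on $k$,
$$\varphi_k(U)\le \frac{j\dim F}{n}+(1-4n^{-4})^k\psi(j).$$
For $k=n^5$ the last term is less than $1/n$. Since dimensions are integers, the lemma follows. ∎

**Lemma 3.2.** If $B\in\operatorname{End}(V)$ has rank $r\ge1$, then $\int\log\|\wedge^rB\|\ge-n^3\delta$. In particular $\int\log\|B\|\ge-n^3\delta$.

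*Proof.* This is a Harder–Narasimhan argument. For a subspace $U$ with basis $x_1,\dots,x_j$, put $h(U)=\int\log\|x_1\wedge\dots\wedge x_j\|$, and put $h(0)=0$. Rescale the archimedean norms so that $h(V)=0$.

Comparison with the standard norm shows that $h$ is bounded below. It is submodular, by the local inequality $\|a\|\|a\wedge b\wedge c\|\le\|a\wedge b\|\|a\wedge c\|$ for decomposable multivectors. Also $h(sU)\le h(U)+n\delta$ for $s\in S$.

Let $\mu$ be the infimum of $h'(U)=h(U)+n\delta\,\psi(\dim U)$. If $0\ne U\ne V$, choose $s\in S$ moving $U$. Then
$$2\mu\le h'(U\cap sU)+h'(U+sU)\le2h'(U)-n\delta.$$
So the infimum is attained at $0$ or $V$, and $\mu=0$. Thus $h(U)\ge-n^3\delta/4$ for all $U$, and likewise in $V^*$.

Finally, $\wedge^rB$ has rank one, and $\int\log\|\wedge^rB\|=h(\operatorname{im}B)+h(\operatorname{im}B^{T})$. ∎

At an archimedean place, let $\operatorname{rk}_tB$ be the number of singular values of $B$ exceeding $t$.

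**Corollary 3.3.**

(a) If $D(g)\le\delta$, then $\operatorname{rank}(g-1)\le\int_\infty\|u_g-1\|_2^2+3n^3\delta$.

(b) Let $B$ have rank $r$ and be a signed sum of $q$ elements of displacement at most $\delta$. For $0<t<1$,
$$\Big(r-\int_\infty\operatorname{rk}_tB\Big)\log\frac1t\le r\log q+(qn+n^3)\delta .$$

*Proof.* (a) Let $r=\operatorname{rank}(g-1)$ and $\ell=\ell_v(g)$. At finite places $\|g-1\|\le e^\ell$. At an archimedean place let $a_i$ be the singular values of $u_g-1$. The $i$th singular value of $g-1$ is at most $e^\ell(a_i+\ell)$, whose logarithm is at most $2\ell+(a_i^2-1)/2$. Sum over $i\le r$ and apply Lemma 3.2.

(b) Let $\ell$ be the sum of the $q$ local displacements. Then $\log\|\wedge^rB\|$ is at most $r\ell$ at finite places. At archimedean places it is at most $r(\ell+\log q)-(r-\operatorname{rk}_tB)\log(1/t)$. Apply Lemma 3.2. ∎

## 4. The spectrum of an almost isometry

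Fix $g\in\Gamma$ with $D(g)\le\delta$, and write $\ell=\ell_v(g)$. A ratio $z$ of two eigenvalues of $g$ has $h(z)\le2\delta$.

We begin with a standard Vandermonde estimate, a simple quantitative substitute for Bilu's equidistribution theorem. Put $T=\lceil\delta^{-1/16}\rceil$. If $z$ is not a root of unity of order less than $T$, define
$$E_v(z)=\binom T2^{-1}\sum_{0\le i<j<T}\log|z^{j-i}-1|_v .$$
By Hadamard's inequality, $\prod_{i<j}|x^{j-i}-1|\le T^{T/2}$ on the unit circle. The maximum principle then gives
$$E_v(z)\le\frac{\log T}{T-1}+T\log^+|z|_v$$
at archimedean places. At finite places the same bound holds without the first term. Since $\int E_v(z)=0$,
$$\int|E_v(z)|\ \text{ is small.}\tag{1}$$

Let $P_\lambda$ be the projections onto the generalized eigenspaces of $g$.

**Lemma 4.1.** At each archimedean place there are mutually orthogonal self-adjoint projections $\Pi_\lambda$ with sum $1$ such that
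$$\kappa_v=\max_\lambda\big(\|P_\lambda-\Pi_\lambda\|+\|(g-\lambda)P_\lambda\|\big)$$
has $\int_\infty\log(1+\kappa_v)$ small.

*Proof.* Call a place *good* if $\ell\le\delta^{1/2}$ and $|z-1|\ge T^{-2}$ for every eigenvalue ratio $z\ne1$. Call it *bad* otherwise. Let $\Delta$ be the minimum of $1$ and the distances between distinct eigenvalues.

Suppose $0<|z-1|_v<T^{-2}$. Then $z$ is not a root of unity of order less than $T$. Moreover $|z^k-1|\le2T|z-1|\le|z-1|^{1/4}$ for $k<T$, so $E_v(z)\le\frac14\log|z-1|_v$. By (1), the bad places have small weight, and
$$\int_{\rm bad}\big(1+\ell+\log(1/\Delta)\big)\ \text{ is small.}\tag{2}$$

Triangularize $g$ in an orthonormal basis: $g=\sum\lambda\Pi_\lambda+N$ with $N$ strictly triangular. Then $\|N\|_2^2\le n(e^{2\ell}-e^{-2\ell})$. The operators $P_\lambda$ and $(g-\lambda)P_\lambda$ are the Cauchy integrals of $(x-g)^{-1}$ and $(x-\lambda)(x-g)^{-1}$ over the circle $|x-\lambda|=\Delta/2$.

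At a good place, $\|N\|=O(\sqrt n\,\delta^{1/4})$ and $\Delta=\Omega(\delta^{1/8})$. Comparing with the resolvent of $\sum\lambda\Pi_\lambda$ gives $\kappa_v=O(\|N\|/\Delta)$, which is small.

At every place, on this circle,
$$\|(x-g)^{-1}\|\le\frac{\|x-g\|^{n-1}}{|\det(x-g)|}\le(6e^\ell/\Delta)^n.$$
So (2) controls the bad places. ∎

**Proposition 4.2.** Let $g\in\Gamma$ with $D(g)\le\delta$.

(a) The eigenvalues of $g$ are roots of unity.

(b) If $g$ has finite order, then $D(g^k)$ is small, uniformly in $k$.

(c) If $\delta\le\exp(-A_1\sqrt{n\log n})$ for a sufficiently large absolute $A_1$, then $g$ has finite order.

*Proof.* (a) Suppose not. Since $\det g=1$, we can split the eigenvalues into nonempty multisets $\mathcal A,\mathcal B$ so that no ratio $\lambda/\mu$ with $\lambda\in\mathcal A$, $\mu\in\mathcal B$ is a root of unity. Let $P$ be the spectral projection belonging to $\mathcal A$.

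By (1) and averaging, there is $1\le k<T$ for which
$$R=\prod_{\lambda\in\mathcal A,\,\mu\in\mathcal B}(\lambda^k-\mu^k)\neq0$$
has $\int_\infty\log|R|$ bounded above by a small quantity. By the Bézout identity for the resultant, $RP$ is a polynomial with integer coefficients, of total degree at most $n^2$, in $g^k$ and its eigenvalues. The product formula gives
$$\int_{\rm fin}\log\|P\|\le n^2T\delta+\int_\infty\log|R|.$$
The left side is nonnegative, so it is small.

If $P$ commuted with all its $G$-conjugates, these would be commuting idempotents and hence finite in number. The connected group $G$ would then centralize $P$, contradicting irreducibility. So by Lemma 2.1 there is $w\in S^{n^2}$ such that $Q=wPw^{-1}$ satisfies $B=PQ-QP\ne0$.

At finite places $\|B\|\le\|P\|^2e^{2\ell(w)}$. At archimedean places $P$ is within $n\kappa_v$ of an orthogonal projection, so
$$\|B\|\le2\,\|P-\tfrac12\|\,\|Q-\tfrac12\|\le\tfrac12(1+2n\kappa_v)^2e^{2\ell(w)}.$$
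Hence $\int\log\|B\|$ is at most $-\log2$ plus a small quantity. This contradicts Lemma 3.2.

(b) At archimedean places, $g^k=\sum\lambda^kP_\lambda$ has norm at most $1+n\kappa_v$. At finite places its norm is at most $e^{n\ell}$, because $g^k$ is a combination of $1,g,\dots,g^{n-1}$ with algebraic integer coefficients.

(c) Let $\prod_\mu(x-\mu)^{m_\mu}$ be the minimal polynomial of $g$. Suppose that the largest exponent $m=m_\lambda$ is at least $2$. Then
$$B=(g-\lambda)^{m-1}\prod_{\mu\ne\lambda}(g-\mu)^{m_\mu}=\big((g-\lambda)P_\lambda\big)^{m-1}\prod_{\mu\ne\lambda}(\lambda-\mu)^{m_\mu}$$
is nonzero. The first expression gives $\int_{\rm fin}\log\|B\|\le n\delta$. Lemma 4.1 gives $\int_\infty\log\kappa_v\le-\Omega(\log(1/\delta))$.

If $\lambda/\mu$ has order $k$, then $\int_\infty\log|\lambda-\mu|=\Lambda(k)/\phi(k)\le2(\log k)/k$, where $\Lambda$ is the von Mangoldt function. At most $\phi(k)$ values of $\mu$ give order $k$. With $y=3\sqrt{n\log n}$, Chebyshev's estimate gives
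$$\sum_{\mu\ne\lambda}\int_\infty\log|\lambda-\mu|\le\sum_{k\le y}\Lambda(k)+\frac{2n\log y}{y}=O(\sqrt{n\log n}).$$
Therefore
$$\int\log\|B\|\le n\delta-(m-1)\,\Omega(\log(1/\delta))+m\,O(\sqrt{n\log n}),$$
contradicting Lemma 3.2. So $g$ is diagonalizable, and by (a) it has finite order. ∎

## 5. Almost isometries have large support

Shrinking supports by commutators is a classical idea for permutation groups; see [BBS]. Here there is no spectral gap available to put conjugates in general position. Corollary 3.3(b) takes its place.

**Proposition 5.1.** There are absolute constants $c>0$ and $A_2$ with the following property. Suppose $\delta\le n^{-A_2}$, and $g\in\Gamma$ satisfies $D(g)\le\delta$ and $0<r=\operatorname{rank}(g-1)\le cn$. Then some $g'\in\Gamma$ satisfies
$$D(g')\le n^{A_2}\delta,\qquad 0<\operatorname{rank}(g'-1)\le r/2 .$$

*Proof.* Fix the constants
$$\theta=10^{-4},\qquad m=10^{13},\qquad c=\frac{\theta}{300m},\qquad t=(2m)^{-200/\theta}.$$
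Let $M=n^b$, where $b\ge2m$ is a sufficiently large absolute integer, and take $A_2=3b$.

Put $\Sigma=S\cup\{g,g^{-1}\}$. Every element of $\Sigma^{12M}$ has displacement at most $1/M$. *In this proof, "small" and "at most places" refer to the parameter $1/M$ in place of $\delta$.* The implied constants do not depend on $b$. So small quantities can be made less than any prescribed absolute constant.

**Step 1: an almost invariant operator.** Consider families of Hermitian operators indexed by the archimedean places. Give them the inner product $\langle X,X'\rangle=\int_\infty\operatorname{tr}(XX')$, with norm $|X|$. Put
$$Y=(u_g-1)(u_g-1)^*,\qquad Y_w=u_wYu_w^*.$$
Then $0\le Y\le4$. At most places $u_g-1$ is within a small distance of an operator of rank $r$. Hence $\operatorname{tr}Y\le5r$, both at most places and on average, and $|Y|^2\le17r$.

Let $X_k$ be the point of least norm in the convex hull $\mathcal C_k$ of $\{Y_w:w\in\Sigma^k\}$. For $X'\in\mathcal C_k$,
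$$\langle X_k,X'\rangle\ge|X_k|^2,\qquad|X'-X_k|^2\le|X'|^2-|X_k|^2.\tag{3}$$
Choose $k<M$ with $|X_k|^2-|X_{k+1}|^2\le17n/M$, and put $X=X_k$. At every place, $0\le X\le4$ and $\operatorname{tr}X=\operatorname{tr}Y$.

For $s\in\Sigma$, the family $u_sXu_s^*$ has norm $|X|$ and lies within a small distance of $\mathcal C_{k+1}$. By (3) it lies within a small distance of $X_{k+1}$. This includes $s=1$. Applying the triangle inequality along a word, we obtain that
$$|u_wXu_w^*-X|\ \text{ is small for every }w\in\Sigma^{n^5}.\tag{4}$$

**Step 2: $|X|^2<\theta r$.** Suppose that $|X|^2\ge\theta r$. We will construct an operator with too many tiny nonzero singular values.

At each place choose a threshold in $[\theta/20,\theta/10]$ at distance $\Omega(1/n)$ from the spectrum of $X$. Let $Z$ be the spectral projection of $X$ above this threshold.

Computing in an eigenbasis of $X$ gives $\|Zu-uZ\|_2\le O(n)\|Xu-uX\|_2$ for every $u$. So by (4), for each $w\in\Sigma^{n^5}$, the operator $Zw-wZ$ is small at most places. Also, at most places,
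$$\operatorname{rank}Z\le100r/\theta\le\theta mr/300 .$$

By (3) and the inequality $X\le4Z+\theta/10$,
$$\theta r\le\langle X,Y\rangle\le4\langle Z,Y\rangle+\theta r/2.$$
Thus $\int_\infty\|Z(u_g-1)\|_2^2\ge\theta r/8$.

Let $a=a_v$ be the number of singular values of $Z(u_g-1)$ exceeding $\sqrt{\theta/20}$. All its singular values are at most $2$, and at most places all but $r$ of them are small. So $\theta r/8\le4\int_\infty a+\theta r/20$ up to a small error. Hence
$$\int_\infty a\ge\theta r/60.\tag{5}$$

At most places, the rank $r$ operator $g-1$ is within a small distance of the block diagonal operator
$$Z(u_g-1)Z+(1-Z)(u_g-1)(1-Z).$$
The first block has at least $a$ singular values above $\frac12\sqrt{\theta/20}$. So all but $r-a$ singular values of the second block are small. Consequently, at most places,
$$g-1=Z(g-1)+R+(\text{small}),\qquad\operatorname{rank}R\le r-a.\tag{6}$$

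Apply Lemma 3.1 repeatedly to choose $x_i,y_i\in S^{n^5}$, for $1\le i\le m$, such that both
$$\sum_ix_i\operatorname{im}(g-1)\subset V\quad\text{and}\quad\sum_iy_i^T\operatorname{im}(g-1)^T\subset V^*$$
have dimension at least $mr-m^2r^2/(2n)$. Put
$$B=\sum_{i=1}^mx_i(g-1)y_i .$$
This operator factors through a space of dimension $mr$, and the ranks of the two factors are the dimensions just bounded. Sylvester's rank inequality gives
$$mr\ge\operatorname{rank}B\ge mr(1-mr/n)\ge mr(1-\theta/300).$$

On the other hand, (6) shows that at most places $B$ is within a small distance of $ZB+\sum x_iRy_i$. At those places $\operatorname{rk}_tB\le\theta mr/300+m(r-a)$. By (5), up to a small error,
$$\operatorname{rank}B-\int_\infty\operatorname{rk}_tB\ge\theta mr\Big(\frac1{60}-\frac2{300}\Big)=\frac{\theta mr}{100}.$$
Corollary 3.3(b), with $q=2m$, now gives $2mr\log2m\le mr\log2m$ up to a small error. This contradiction completes Step 2.

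**Step 3: a smaller nontrivial commutator.** Sample $m$ times independently from a convex combination representing $X$. This yields $w_1,\dots,w_m\in\Sigma^k$ with
$$\Big|\frac1m\sum_iY_{w_i}\Big|^2\le|X|^2+\frac{17r}m\le2\theta r.$$
By Cauchy–Schwarz, for *every* $w\in\Gamma$ there is an index $i$ with
$$\langle Y_{w_i},Y_w\rangle\le\sqrt{34\theta}\;r<0.06\,r.\tag{7}$$

Put $g_i=w_igw_i^{-1}$. Since $g$ is not scalar, for each $i$ some entry of $g_i\,wgw^{-1}-wgw^{-1}g_i$ is a nonzero function of $w\in G$. The product of these $m$ functions is nonzero because $G$ is connected. It is a matrix coefficient of a representation of dimension $n^{2m}\le M$. By Lemma 2.1 there is $w\in S^M$ such that $wgw^{-1}$ commutes with none of the $g_i$.

For this $w$, choose $i$ as in (7). Let $g'$ be the group commutator $[g_i,wgw^{-1}]$. Then $g'\ne1$ and $D(g')\le12M\delta\le n^{A_2}\delta$.

Put $\alpha=u_{w_i}u_gu_{w_i}^*$ and $\beta=u_wu_gu_w^*$. At most places $u_{g'}$ is within a small distance of $[\alpha,\beta]$. Moreover
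$$\|[\alpha,\beta]-1\|_2\le\|(\alpha-1)(\beta-1)\|_2+\|(\beta-1)(\alpha-1)\|_2=2\sqrt{\operatorname{tr}(Y_{w_i}Y_w)}.$$
By (7) and Corollary 3.3(a), $\operatorname{rank}(g'-1)$ is at most $0.24\,r$ plus a small quantity. It is therefore at most $r/2$. ∎

**Corollary 5.2.** If $\delta\le n^{-A_2(1+\log_2n)}$, then every $g\in\Gamma\setminus\{1\}$ with $D(g)\le\delta$ has $\operatorname{rank}(g-1)>cn$.

*Proof.* Otherwise, applying Proposition 5.1 a total of $1+\lfloor\log_2n\rfloor$ times produces a rank strictly between $0$ and $1$. ∎

## 6. Few primes, and a trace identity

The next proof plays congruences at two primes against each other, in the spirit of Blichfeldt's work on finite primitive groups [Bl].

**Lemma 6.1.** Suppose that $\Gamma$ preserves a lattice at each finite place, and that $\delta\le\exp(-A_3\log^2n)$ for a sufficiently large absolute $A_3$. If $g\in\Gamma$ has finite order and $D(g)\le\delta$, then its order has $O(\log n)$ distinct prime factors.

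*Proof.* Write $g=\prod_pg_p$, where $g_p$ is a power of $g$ of $p$-power order. By Proposition 4.2(b), each $D(g_p)$ is small.

Choose an eigenvalue $\lambda=\prod_p\lambda_p$ of $g$ uniformly at random, counting multiplicity, where $\lambda_p$ has $p$-power order. Let $H_p$ be the conditional Shannon entropy of $\lambda_p$ given $\lambda/\lambda_p$. The chain rule gives
$$\sum_pH_p\le\log n.$$
So only $O(\log n)$ primes have $H_p>c/20$. If $g_p\ne1$ is scalar, then $p\mid n$, and there are at most $\log_2n$ such primes. It remains to show that at most one prime has both $g_p$ non-scalar and $H_p\le c/20$.

Let $p$ be such a prime, and take a $\Gamma$-invariant lattice at a place $v\mid p$. The element $gg_p^{-1}$ has order prime to $p$, so the lattice is the direct sum of its eigenlattices. In each of these, take the eigenvectors of $g_p$ for its most frequent eigenvalue there. They form a saturated sublattice on which $g_p$ is trivial modulo the maximal ideal.

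The entropy of a distribution is at least one minus its largest probability. Hence the reduction $\bar g_p$ satisfies
$$\operatorname{rank}(\bar g_p-1)\le nH_p\le cn/20.\tag{8}$$

Suppose $q\ne p$ is another such prime. By Lemma 2.1 there is $w\in S^{n^2}$ with $x=[g_p,wg_qw^{-1}]\ne1$. The displacement of $x$ is small. For $A_3$ large, Proposition 4.2 and Corollary 5.2 therefore apply to $x$ after increasing $\delta$. In particular, the eigenvalues of $x$ are roots of unity.

By (8), the reduction of $x-1$ at $v$ has rank at most $cn/10$. So all but at most $cn/10$ eigenvalues of $x$ reduce to $1$, and hence have $p$-power order. The same holds for $q$. Thus all but at most $cn/5$ eigenvalues of $x$ equal $1$.

At most places, $\|u_x-1\|_2^2=2n-2\operatorname{Re}\operatorname{tr}u_x$ is therefore at most $4cn/5$ plus a small quantity. Corollary 3.3(a) gives $\operatorname{rank}(x-1)\le cn$, contradicting Corollary 5.2. ∎

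In the next statement no adelic norm is fixed in advance.

**Proposition 6.2.** There are absolute constants $C_0,C_1$ such that, with $R=\lceil\exp(C_0L(n))\rceil$, the following cannot both hold:

* every element of $S^R$ has finite order;
* $\hat h(S)\le\exp(-C_1L(n))$.

*Proof.* Assume both. We may take $R\ge n^2$, so (J3) gives $\rho_v(S)=1$ at all finite places. Thus the traces of $\Gamma$ are integral. By Burnside's theorem $\Gamma$ contains a basis of $\operatorname{End}(V)$. Pairing with this basis shows that $\Gamma$ is bounded at each finite place, so it preserves a lattice there.

Take $C_1$ large in terms of $C_0$. Lemma 2.2 then supplies an adelic norm for which Lemma 6.1 applies to every element of $S^R$. So there is $k=O(\log n)$, with constant independent of $C_0$ and $C_1$, such that each of these elements has order with fewer than $k$ distinct prime factors.

Let $\mathcal P$ be the set of the first $k$ primes. For $p\in\mathcal P$, choose $\sigma_p\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ raising every root of unity of order prime to $p$ to its $p$th power. Define
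$$f(g)=\prod_{p\in\mathcal P}\big(\operatorname{tr}(g^p)-\sigma_p(\operatorname{tr}g)\big).$$
For $g\in S^R$, some $p\in\mathcal P$ does not divide the order of $g$, and the corresponding factor vanishes. So $f=0$ on $S^R$.

The function $\operatorname{tr}(g^p)$ is linear in $g^{\otimes p}$, and $g\mapsto\sigma_p(g)$ is a representation of $\Gamma$. So $f$ is a matrix coefficient of a representation of dimension at most
$$\prod_{p\in\mathcal P}(n^{2p}+n^2)\le n^{O(k^2\log2k)}\le\exp(O(L(n))).$$
Choose $C_0$ so that this is at most $R$. By Lemma 2.1, $f$ vanishes on all of $\Gamma$.

Some $\gamma\in\Gamma$ has an eigenvalue that is not a root of unity. Otherwise, since the eigenvalues have bounded degree over $\mathbb Q$, the trace would take finitely many values on $\Gamma$. It would then be constant on $G$, which is false.

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\gamma$. Replace $\gamma$ by a power so that all the $\lambda_i$ and $\sigma_p\lambda_i$ generate a torsion-free group $\Theta$. We have $f(\gamma^j)=0$ for all $j\in\mathbb Z$. By linear independence of characters,
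$$\prod_{p\in\mathcal P}\Big(\sum_i[\lambda_i^p]-\sum_i[\sigma_p\lambda_i]\Big)=0\quad\text{in }\mathbb Z[\Theta].$$
This ring is a domain, so for some $p$ the multisets $\{\lambda_i^p\}$ and $\{\sigma_p\lambda_i\}$ coincide. Taking heights gives $p\sum h(\lambda_i)=\sum h(\lambda_i)$. By Kronecker's theorem every $\lambda_i$ is a root of unity, a contradiction. ∎

## 7. Groups that are not virtually solvable

Let $S\subset\mathrm{GL}_d(\overline{\mathbb Q})$ generate a group $\Gamma$ that is not virtually solvable.

**Lemma 7.1.** There are $G\subset\mathrm{SL}_n$ as in the standing assumptions, with $n\le d$, and a finite symmetric set $S'\ni1$ generating a Zariski dense subgroup of $G$, with the following properties.

(a) For each $g\in S'^k$ there is $\gamma\in S^{12dk}$ such that $\operatorname{Ad}g$ on $\operatorname{Lie}G$ is a subquotient of conjugation by $\gamma$ on $d\times d$ matrices. In particular, if $\gamma$ is of finite order or is diagonalizable, then so is $g$.

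(b) $\hat h(S')\le24d^2\,\hat h(S)$.

*Proof.* Let $H$ be the Zariski closure of $\Gamma$. The quotient of $\operatorname{Lie}H$ by its radical is a nonempty sum of at most $d$ simple ideals. Fix one of them, $\mathfrak g$. By Levi's theorem, $\mathfrak g$ has a nontrivial irreducible representation of dimension $n\le d$. Let $G\subset\mathrm{SL}_n$ be the corresponding connected group.

The elements of $\Gamma$ that preserve $\mathfrak g$ and act on it by inner automorphisms form a subgroup $\Gamma_1$ of index at most $6d$. It contains $\Gamma\cap H^\circ$, so its image in $\operatorname{Ad}G$ is Zariski dense. Let $S'$ be the preimage in $G$ of the image of $\Gamma_1\cap S^{12d}$. Schreier's lemma gives the density, and (a) holds by construction.

The weights of an irreducible representation are connected by root steps. So a ratio of two eigenvalues of $g$ is a product of fewer than $n$ eigenvalues of $\operatorname{Ad}g$. Since $\det g=1$, for $g\in S'^k$ we get
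$$\operatorname{spr}_v(g)\le\operatorname{spr}_v(\operatorname{Ad}g)^n\le\rho_v(S)^{24dkn}.$$
Now (J1) gives (b). ∎

**Proof of Theorem 1 for such $\Gamma$.** Suppose that $S'^{\,2n^3M}$ consists of torsion elements. Apply (J2) to $S'^M$ at archimedean places and (J3) to $S'$ at finite places. This gives
$$\hat h(S')\le\frac{\log(2^8n^5)}{M}.$$
For a suitable $M=\exp(O(L(n)))$ this contradicts Proposition 6.2. By Lemma 7.1(a), some word in $S$ of length $\exp(O(L(d)))$ has infinite order. ∎

**Proof of Theorem 2.** By Lemma 7.1(b) it suffices to bound $\hat h(S')$ from below. Let $R$ be as in Proposition 6.2, and let $C$ be sufficiently large.

(1) Suppose $\hat h(S')\le\exp(-C\sqrt{n\log n})$. Since $L(n)=O(\sqrt{n\log n})$, Lemma 2.2 and Proposition 4.2(c) show that $S'^R$ consists of torsion elements. This contradicts Proposition 6.2.

(2) Suppose $\hat h(S')\le\exp(-CL(n))$. By Lemma 2.2 and Proposition 4.2(a), all eigenvalues of elements of $S'^R$ are roots of unity. These elements are diagonalizable, hence torsion. This again contradicts Proposition 6.2.

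(3) Suppose $\hat h(S')\le n^{-C}$. In the same way, for $g\in S'^{\,n^4}$ the eigenvalues of $\operatorname{Ad}g$ are roots of unity. By Lemma 7.1(a) and neatness they all equal $1$. Lemma 2.1 then gives $\operatorname{tr}\operatorname{Ad}g=\dim G$ on all of $G$, which is false. ∎

## 8. Completion of the proof of Theorem 1

The following lemma uses the standard structure theory of finite primitive linear groups.

**Lemma 8.1.** Every finite subgroup $F\subset\mathrm{PGL}_N(\mathbb C)$ has an orbit of size at most $\exp(C_2\log^2N)$ on $\mathbb P^{N-1}(\mathbb C)$, where $C_2$ is absolute.

*Proof.* Induct on $N$, the case $N=1$ being trivial. If $F$ is reducible, restrict to an invariant subspace. If it is imprimitive with $k$ blocks, apply induction to a block stabilizer, which costs a factor $k$. If it preserves each factor of a nontrivial tensor decomposition, use decomposable vectors. The required bound survives all three operations when $C_2\ge2$.

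By Clifford theory we may therefore assume that a minimal normal subgroup $M$ of $F$ is irreducible. By Schur's lemma, the centralizer of $M$ in $\mathrm{PGL}_N$ embeds in $\operatorname{Hom}(M,\mathbb C^\times)$.

If $M$ is abelian, then $|M|=N^2$. So $|F|\le N^2|\operatorname{Aut}M|\le\exp(O(\log^2N))$.

Otherwise $M=T^b$ with $T$ nonabelian simple, and $F\subset\operatorname{Aut}(T)\wr \mathrm{Sym}(b)$. The representation of $M$ is a tensor product of $b$ irreducible projective representations of $T$ of a common dimension $a\ge2$, so $N=a^b$.

If $|T|\le\exp(O(\log^2a))$, then, since $T$ is 2-generated, $|F|\le|T|^{2b}b!\le\exp(O(\log^2N))$. By the classification, this covers all $T$ except $\mathrm{Alt}(m)$ with $m/\log a$ larger than any chosen constant. Indeed, a simple group of Lie type of rank $j$ over $\mathbb F_q$ has order $q^{O(j^2)}$, and $a\ge q^{\Omega(j)}$ by Landazuri–Seitz [LaS].

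Consider the remaining case. Faithful representations of the double cover of $\mathrm{Alt}(m)$ have dimension $2^{\Omega(m)}$, and nontrivial representations of $\mathrm{Alt}(m)$ have dimension at least $m-1$; see [KL, §5.3]. So $m\le a+1$, and each tensor factor is a constituent of a Specht module of dimension at most $2a$. Let $\lambda$ be its partition, and put $k=m-\max(\lambda_1,\lambda_1')$.

Let $e$ be the maximum of $i+j-1$ over the boxes $(i,j)$ of $\lambda$. Filling the $e$ antidiagonals successively, each in any order, gives at least $2^{m-e}$ standard tableaux. If the maximum occurs in the first row or column, then $m-e\ge k$. Otherwise $e\le3ij/4\le3m/4$. In both cases $2a\ge2^{k/4}$, so $k=O(\log a)$.

Since $m/\log a$ is large, it follows that $\lambda\ne\lambda'$. So the Specht module stays irreducible on $\mathrm{Alt}(m)$. By the branching rule it contains a nonzero vector fixed by $\mathrm{Alt}(m-k)$, a subgroup of index at most $m^k\le\exp(O(\log^2a))$. The tensor product of these vectors spans a line whose $F$-orbit has size at most
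$$2^b\,b!\,\exp(O(b\log^2a))\le\exp(O(\log^2N)).\qquad∎$$

### Virtually solvable groups over $\overline{\mathbb Q}$

Let $\Gamma=\langle S\rangle\subset\mathrm{GL}_d(\overline{\mathbb Q})$ be infinite and virtually solvable, with Zariski closure $H$. Then $H^\circ$ is solvable and nontrivial.

Suppose first that $H^\circ$ is not unipotent. Then it acts nontrivially on some $H$-composition factor of $\overline{\mathbb Q}^{\,d}$. By the Clifford and Lie–Kolchin theorems, this factor is a sum of weight spaces of $H^\circ$, permuted by $H$. The stabilizer in $\Gamma$ of a weight space of nontrivial weight has index at most $d$, and its determinant on that space has infinite image. So one of its generators in $S^{2d}$ has infinite order.

Now suppose that $H^\circ=U$ is unipotent. Put $W=U/[U,U]$, a nonzero vector space of dimension at most $d^2$. The extension $H/[U,U]$ of the finite group $H/U$ by $W$ splits. So $H$ acts affinely on $W$ with finite linear part, and $U$ acts by translations.

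By Lemma 8.1 applied to $W^*$, some subgroup $\Gamma_1\supset\Gamma\cap U$ of index $j\le\exp(O(\log^2d))$ in $\Gamma$ has linear part preserving a hyperplane $W_1$. It acts affinely on the line $W/W_1$. Since $\Gamma\cap U$ is dense in $U$, this action has infinite image.

The group $\Gamma_1$ is generated by elements of $S^{2j}$. If their images in the affine group of the line commute, then one of them has infinite order. Otherwise the commutator of two of them acts as a nontrivial translation. In either case $S^{8j}$ contains an element of infinite order.

Together with §7, this proves the upper bound over $\overline{\mathbb Q}$.

### Arbitrary fields

Let $\Gamma=\langle S\rangle$ be an infinite subgroup of $\mathrm{GL}_d$ over any field. The Burnside–Schur theorem holds in every characteristic [We, Ch. 4], so $\Gamma$ contains an element $\gamma$ of infinite order.

In characteristic zero, let $R$ be the $\overline{\mathbb Q}$-algebra generated by the entries of $S$ and the eigenvalues of $\gamma$. There is a $\overline{\mathbb Q}$-algebra homomorphism $R\to\overline{\mathbb Q}$ under which $\gamma$ keeps infinite order:

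* If an eigenvalue is transcendental, it takes all but finitely many values under such homomorphisms. Send it to an integer greater than $1$.
* If an eigenvalue is algebraic and not a root of unity, any homomorphism works.
* Otherwise some power $\gamma^k\neq1$ is unipotent. Keep one entry of $\gamma^k-1$ nonzero.

A word whose specialization has infinite order itself has infinite order. So the bound over $\overline{\mathbb Q}$ applies.

In characteristic $p$, which is the easy case as noted in [B1], $\gamma$ has an eigenvalue $\lambda$ transcendental over $\mathbb F_p$. Choose a non-archimedean absolute value with $|\lambda|>1$. Then $\rho(S)>1$. By (J3), some element of $S^{d^2}$ has an eigenvalue of absolute value greater than $1$, and so has infinite order.

### The lower bound

Take the $d-1$ adjacent transposition matrices, together with the involution that sends $e_1\mapsto2e_d$ and $e_d\mapsto e_1/2$ and fixes the other basis vectors. They generate the affine symmetric group, which is infinite. Any $d-1$ of them are simultaneously conjugate to permutation matrices by a diagonal matrix. So every word of length less than $d$ has finite order, and $N(d)\ge d$. This completes the proof of Theorem 1. ∎
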